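\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{corX}[thmX]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notat}[equation]{Notation}

\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sub}{\subseteq}
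\newcommand{\pf}[1]{\langle\!\langle #1]\!]}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The growth of Pfister numbers in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We determine, up to a constant factor, how many $3$-fold Pfister forms are needed to express an $n$-dimensional quadratic form with trivial Arf and Clifford invariants over a field of characteristic two.
  In the worst case the number has order $2^{n/4}$.
  This is the order of the lower bound which Brosnan, Reichstein and Vistoli obtained in the other characteristics.
  We also deduce that the classifying stacks of the even spin groups are stably rational in characteristic two.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\setlength{\parindent}{0em}
\parskip 0.75em

\section*{Introduction}

\subsection{Main results}

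A quadratic form of even dimension with trivial discriminant and Clifford invariant is Witt equivalent to a sum of $3$-fold Pfister forms, with signs.
This is a theorem of Merkurjev \cite{MerkurjevK2} in characteristic different from two, and of Sah \cite{Sah} in characteristic two.
The subject of this paper is the length of such a sum.

The least possible length is called the \emph{$3$-Pfister number} of the form.
Given a field $k$ and an even integer $n>0$, write $\Pf_k(3,n)$ for its supremum over all such forms of dimension $n$, defined over all extensions of $k$.
The analogous numbers for $1$-fold and $2$-fold Pfister forms grow linearly in $n$ (see \cite{BRV,PST}).
Brosnan, Reichstein and Vistoli \cite{BRV} discovered that the next case is very different:

\begin{thm}\label{thm:intro/BRV}
  Let $k$ be a field of characteristic different from two.
  For every even $n>0$ we have
  \[ \Pf_k(3,n) \ge \frac{2^{(n+4)/4}-n-2}{7}. \]
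\end{thm}

This leaves the actual order of growth open.
The bound is deduced from the essential dimension of $\Spin_n$, which has order $2^{n/2}$, and a square root is lost in the deduction.
In the other direction, small dimensions are covered by classification results, but to our knowledge the literature contains no exponential upper bound in any characteristic.

We determine the order of growth in characteristic two, where it turns out that the square root is really there (see Theorems~\ref{thm:upper} and~\ref{thm:lower}):

\begin{thmX}[Growth of Pfister numbers]\label{thm:intro/growth}
  Let $k$ be a field of characteristic two.
  For every even $n>0$ we have
  \[
    \frac{1}{3}\Bigl(2^{n/4}-\frac{n}{2}-1\Bigr) < \Pf_k(3,n) \le 3\cdot 2^{n/4}.
  \]
\end{thmX}

The main point is the upper bound.
It is proven by an explicit decomposition, which works over every field of characteristic two and requires no field extension.
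The lower bound is an adaptation of the argument of \cite{BRV}.

We do not determine the order of growth of $\Pf_k(3,n)$ in characteristic different from two.
Our proof uses an additivity property of binary forms which fails there.

\subsection{Variants and consequences}

\subsubsection{Scaled Pfister forms}

Some authors allow scalar multiples of Pfister forms as summands.
Such a multiple is a sum of two Pfister forms in the Witt group.
The resulting number therefore lies between $\frac12\Pf_k(3,n)$ and $\Pf_k(3,n)$, and again has order $2^{n/4}$.

\subsubsection{Mixed characteristic}

The upper bound extends to henselian local rings with residue characteristic two (Corollary~\ref{cor:hensel}).
In particular, it applies to forms with good reduction over henselian valued fields of mixed characteristic $(0,2)$.

\subsubsection{Symbol length}

The exponential growth disappears modulo $4$-fold Pfister forms: there, $n(n-2)/8$ summands suffice (Corollary~\ref{cor:symbol}).
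By Kato's isomorphism \cite{Kato}, this bounds the symbol length of the degree three cohomological invariant of the form.

\subsubsection{Spin groups}

Noether's problem for an algebraic group $G$ asks whether the classifying stack $BG$ is stably rational.
In characteristic different from two, Merkurjev \cite{MerkurjevRetract} has conjectured that $B\Spin_n$ is not even retract rational for large $n$.
The parametrization used to prove Theorem~\ref{thm:intro/growth} gives the opposite answer in characteristic two (see Theorem~\ref{thm:spin}):

\begin{corX}\label{cor:intro/spin}
  Let $k$ be a field of characteristic two and $n\ge 4$ an even integer.
  Then the classifying stack of the split group $\Spin_n$ over $k$ is stably rational.
\end{corX}

\subsection{Proof}

We outline the proof of the upper bound.
Let $F$ be a field of characteristic two.
The $2$-fold Pfister forms can be written as the values of a symbol $D(w,u)$, which behaves like the differential form $w\,du$.
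In the Witt group this symbol is additive in both variables, and it satisfies the Leibniz rule up to a single $3$-fold Pfister form.
The link between the Witt group and differential forms is due to Sah \cite{Sah} and Kato \cite{Kato}.
What we add is a count of the error terms.

Let $b_1,\dots,b_s\in F$ be $2$-independent.
For $x\in F^2(b_1,\dots,b_s)$, consider the error in the chain rule,
\[
  R(w,x) = D(w,x) - \sum_{i} D\Bigl(w\,\frac{\partial x}{\partial b_i},\,b_i\Bigr).
\]
We show that a form of dimension $2m$ with trivial invariants is a sum of $m-s+1$ such errors, for some $s\le m$.
This rests on an explicit criterion for a product of quaternion algebras to split.
The criterion is a special case of Hochschild's description, by means of derivations, of the algebras split by a purely inseparable extension \cite{Hochschild}.

The element $x$ is a sum of $2^s$ monomials, and treating them one at a time costs about $2^s$ Pfister forms.
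Instead we divide the $b_i$ into two groups of about equal size, and regard $x$ as a polynomial in one group with coefficients in the other.
Additions cost nothing, and the Leibniz rule is now needed only about $3\cdot 2^{s/2}$ times.
This is the device by which Paterson and Stockmeyer \cite{PatersonStockmeyer} evaluate a polynomial with few nonscalar multiplications.

For the lower bound we count parameters on a variety of isotropic subspaces, as in \cite{BRV}.
The necessary input could be taken from Karpenko's incompressibility theorem \cite{Karpenko}, or from Totaro's computation of the essential dimension of spin groups in characteristic two \cite{Totaro}.
We give a short direct argument instead (Proposition~\ref{prop:trdeg}).

\subsection{Contents of the paper}

Sect.~\ref{sec:prelim} collects standard facts about quadratic forms in characteristic two.
In Sect.~\ref{sec:chain} we introduce the symbol $D$ and bound the error in the chain rule.
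The splitting criterion is the subject of Sect.~\ref{sec:split}.
Theorem~\ref{thm:intro/growth} is proven in Sect.~\ref{sec:pfister}, and Corollary~\ref{cor:intro/spin} in Sect.~\ref{sec:spin}.

\section{Preliminaries on quadratic forms}
\label{sec:prelim}

From now on all fields have characteristic two.
Our reference for this section is \cite[Ch.~II]{EKM}.

\subsection{Forms}

Let $F$ be a field.
Quadratic forms are always \emph{nonsingular}, meaning that the polar bilinear form is nondegenerate.
They therefore have even dimension.
The Witt group $W_q(F)$ of such forms is killed by $2$, and a form has class zero if and only if it is hyperbolic.

For $a,b\in F$ we write $[a,b]$ for the form $aX^2+XY+bY^2$, and also for its class in $W_q(F)$.
Every form is an orthogonal sum of forms $b[1,a]$, with $a\in F$ and $b\in F^\times$.

\begin{lem}\label{lem:relations}
  The following relations hold in $W_q(F)$:
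  \begin{enumerate}
    \item $[a,b]=[b,a]$;
    \item $[a+a',b]=[a,b]+[a',b]$;
    \item $[c^2a,b]=[a,c^2b]$;
    \item $c[a,b]=[ca,c^{-1}b]$ for $c\ne 0$;
    \item $[1,c^2+c]=0$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Relations (1), (3) and (4) are obtained by exchanging or rescaling the variables; if $c=0$ in (3), both sides are hyperbolic.
  The form in (5) vanishes at $(c,1)$, so it is hyperbolic.

  For (2), let $e,f,e',f'$ be the standard basis of $[a,b]\perp[a',b]$.
  The planes with bases $(e+e',f)$ and $(e',f+f')$ are orthogonal.
  They carry the form $[a+a',b]$ and the hyperbolic form $[a',0]$, respectively.
\end{proof}

\subsection{Pfister forms}

For $b_1,\dots,b_{d-1}\in F^\times$ and $a\in F$, the associated \emph{$d$-fold Pfister form} is
\[
  \pf{b_1,\dots,b_{d-1},a} = \langle 1,b_1\rangle\otimes\cdots\otimes\langle 1,b_{d-1}\rangle\otimes[1,a].
\]
The $d$-fold Pfister forms generate a subgroup $I^d_q(F)\sub W_q(F)$.

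\begin{defn}
  Let $q$ be a form whose class lies in $I^3_q(F)$.
  We denote by $\Pf(q)$ the least $r\ge 0$ such that this class is a sum of $r$ classes of $3$-fold Pfister forms.
  For a field $k$, we denote by $\Pf_k(3,n)$ the supremum of $\Pf(q)$ over all extensions $F/k$ and all $n$-dimensional forms $q$ with class in $I^3_q(F)$.
\end{defn}

\subsection{Invariants}
\label{ssec:invariants}

For $a\in F$ and $b\in F^\times$, the quaternion algebra $[a,b)$ has generators $z,\beta$ and relations
\begin{equation}\label{eq:quat}
  z^2+z=a,\qquad \beta^2=b,\qquad z\beta+\beta z=\beta.
\end{equation}
Its Brauer class is additive in $a$ and multiplicative in $b$.
The \emph{Arf invariant} and the \emph{Clifford invariant} are homomorphisms
\[
  W_q(F)\to F/\{c^2+c : c\in F\}
  \qquad\text{and}\qquad
  W_q(F)\to\Br(F).
\]
They send $b[1,a]$ to the classes of $a$ and of $[a,b)$, respectively.
Both vanish on $I^3_q(F)$.

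\subsection{Independence}
\label{ssec:indep}

Given $b_1,\dots,b_s\in F$ and $S\sub\{1,\dots,s\}$, we put $b_S=\prod_{i\in S}b_i$.
The $b_i$ are \emph{$2$-independent} if the $2^s$ elements $b_S$ are linearly independent over the subfield $F^2$ of squares.
They are then also $2$-independent in any subfield of $F$ containing them.

Suppose the $b_i$ are $2$-independent.
Every element of the field $E=F^2(b_1,\dots,b_s)$ can be written uniquely as $x=\sum_S x_S^2b_S$, with $x_S\in F$.
We denote by $\partial_i$ the $F^2$-linear derivation of $E$ with $\partial_ib_j=\delta_{ij}$, so that
\begin{equation}\label{eq:partial}
  b_i\,\partial_ix=\sum_{S\ni i}x_S^2b_S.
\end{equation}

\section{The chain rule in the Witt group}
\label{sec:chain}

\subsection{The symbol}

\begin{defn}
  For $u,v,w\in F$ we define elements of $W_q(F)$ by
  \begin{align*}
    D(w,u) &= [1,uw]+[u,w],\\
    P(w;u,v) &= D(w,uv)+D(wu,v)+D(wv,u).
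  \end{align*}
\end{defn}

\begin{lem}\label{lem:symbol}
  These elements have the following properties.
  \begin{enumerate}
    \item $D$ is additive in each variable, and $D(c^2w,u)=D(w,c^2u)$ for $c\in F$.
    \item $D(1,u)=0$ and $D(w,1)=0$.
    \item If $u\ne0$, then $D(w,u)=\pf{u,uw}$.
    \item If $uv\ne0$, then $P(w;u,v)=\pf{u,v,uvw}$. If $uv=0$ or $v=1$, then $P(w;u,v)=0$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Claims (1) and (2) follow from Lemma~\ref{lem:relations}(1)--(3), since $W_q(F)$ is killed by $2$.
  Claim (3) holds because $u[1,uw]=[u,w]$.

  For (4), suppose $uv\ne0$ and put $a=uvw$.
  By (3),
  \begin{align*}
    P(w;u,v) &= \pf{uv,a}+\pf{v,a}+\pf{u,a}\\
    &= [1,a]+u[1,a]+v[1,a]+uv[1,a],
  \end{align*}
  which is $\pf{u,v,a}$.
  The remaining cases follow from (1) and (2).
\end{proof}

\subsection{The remainder}

For the rest of this section, fix $2$-independent elements $b_1,\dots,b_s\in F$, where $s\ge0$, and put $E=F^2(b_1,\dots,b_s)$.

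\begin{defn}
  For $w\in F$ and $x\in E$ we put
  \[
    R(w,x)=D(w,x)+\sum_{i=1}^s D(w\,\partial_ix,\,b_i)\in W_q(F).
  \]
\end{defn}

\begin{lem}\label{lem:remainder}
  The remainder $R$ has the following properties.
  \begin{enumerate}
    \item $R$ is additive in each variable, and $R(c^2w,x)=R(w,c^2x)$ for $c\in F$.
    \item $R(w,1)=0$, and $R(w,b_i)=0$ for all $i$.
    \item For $x,y\in E$ we have
    \[ R(w,xy)=R(wx,y)+R(wy,x)+P(w;x,y). \]
  \end{enumerate}
\end{lem}
\begin{proof}
  Claims (1) and (2) follow from Lemma~\ref{lem:symbol}(1),(2) and the $F^2$-linearity of the $\partial_i$.
  For (3), we have $D(w,xy)=D(wx,y)+D(wy,x)+P(w;x,y)$ by the definition of $P$.
  Add to this the identities
  \[ D(w\,\partial_i(xy),b_i)=D(wx\,\partial_iy,b_i)+D(wy\,\partial_ix,b_i) \]
  for $1\le i\le s$.
\end{proof}

\subsection{The main estimate}

\begin{notat}
  We say that an element of $W_q(F)$ \emph{has length at most $r$} if it is a sum of at most $r$ elements $P(w;x,y)$, with $w\in F$ and $x,y\in E$.
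  By Lemma~\ref{lem:symbol}(4), it is then a sum of at most $r$ classes of $3$-fold Pfister forms.
\end{notat}

\begin{lem}\label{lem:monomials}
  Let $I\sub\{1,\dots,s\}$, and let $w_S\in F$ for $S\sub I$.
  Then $\sum_{S\sub I}R(w_S,b_S)$ has length at most $2^{|I|}$.
\end{lem}
\begin{proof}
  If $i\in S$, then Lemma~\ref{lem:remainder}(2),(3) gives
  \[
    R(w,b_S)=R(wb_i,b_{S\smallsetminus\{i\}})+P(w;b_i,b_{S\smallsetminus\{i\}}).
  \]
  By additivity in the first variable, the term indexed by $S$ can thus be absorbed into the term indexed by $S\smallsetminus\{i\}$, at the cost of one element $P$.
  Do this once for each nonempty $S\sub I$, in order of decreasing cardinality.
  Only a term $R(w,1)$ remains, and it vanishes.
\end{proof}

\begin{prop}\label{prop:estimate}
  Let $\{1,\dots,s\}=I\sqcup J$ be a partition, with either part allowed to be empty.
  Let $w_1,\dots,w_t\in F$ and $x_1,\dots,x_t\in E$.
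  Then $\sum_{j=1}^tR(w_j,x_j)$ has length at most
  \[ 2^{|I|}+(t+1)2^{|J|}-t. \]
\end{prop}
\begin{proof}
  Below, $S$ runs over the subsets of $I$ and $T$ over the subsets of $J$.
  Write
  \[
    x_j=\sum_T y_{j,T}\,b_T,
    \qquad
    y_{j,T}=\sum_S c_{j,S,T}^2\,b_S,
  \]
  with $c_{j,S,T}\in F$.
  By Lemma~\ref{lem:remainder}(1),(3),
  \[
    \sum_jR(w_j,x_j)
    =\sum_{j,T}R(w_jb_T,y_{j,T})+\sum_{j,T}R(w_jy_{j,T},b_T)+\sum_{j,T}P(w_j;y_{j,T},b_T).
  \]
  By Lemma~\ref{lem:remainder}(1), the first two sums on the right are equal to
  \[
    \sum_SR\Bigl(\sum_{j,T}c_{j,S,T}^2\,w_jb_T,\ b_S\Bigr)
    \qquad\text{and}\qquad
    \sum_TR\Bigl(\sum_jw_jy_{j,T},\ b_T\Bigr).
  \]
  Lemma~\ref{lem:monomials} bounds their lengths by $2^{|I|}$ and $2^{|J|}$.
  In the third sum the terms with $T=\varnothing$ vanish, so its length is at most $t(2^{|J|}-1)$.
\end{proof}

\section{Splitting products of quaternion algebras}
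\label{sec:split}

\subsection{The splitting criterion}

We work over a ring, with a view to Sect.~\ref{sec:spin}.
Let $\cO$ be a commutative $\mathbf{F}_2$-algebra, and let $a_1,\dots,a_s\in\cO$ and $b_1,\dots,b_s\in\cO^\times$.
Consider the $\cO$-algebra
\[ A=[a_1,b_1)\otimes\cdots\otimes[a_s,b_s), \]
with generators $z_i,\beta_i$ as in \eqref{eq:quat}.
The $\beta_i$ generate a commutative subalgebra $L$, which is free over $\cO$ on the monomials $\beta_S$.

\begin{lem}\label{lem:modules}
  The $A$-module structures on $L$ which extend the action of $L$ by multiplication are in bijection, compatibly with base change, with the families $(u_i)_{1\le i\le s}$ and $(x_S)_{S\ne\varnothing}$ of elements of $\cO$ satisfying
  \begin{equation}\label{eq:split}
    a_i=u_i^2+u_i+\sum_{S\ni i}x_S^2b_S\qquad(1\le i\le s).
  \end{equation}
\end{lem}
\begin{proof}
  Let $\theta_i$ be the $\cO$-linear endomorphism of $L$ which fixes $\beta_S$ if $i\in S$ and kills it otherwise.
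  The $\theta_i$ are commuting derivations, and $\theta_i^2=\theta_i$.

  A module structure of the required kind consists of $\cO$-linear operators $z_i$ on $L$ such that
  \[
    z_i\beta_j+\beta_jz_i=\delta_{ij}\beta_j,\qquad z_iz_j=z_jz_i,\qquad z_i^2+z_i=a_i.
  \]
  The first relations say that $z_i+\theta_i$ commutes with $L$.
  That is, $z_i=\theta_i+\ell_i$ for unique elements $\ell_i=\sum_S\ell_{i,S}\beta_S$ of $L$.

  The second relations now say that $\theta_i(\ell_j)=\theta_j(\ell_i)$ for all $i,j$.
  Compare the coefficients of $\beta_S$ when $i\in S$.
  We get $\ell_{j,S}=\ell_{i,S}$ if $j\in S$, and $\ell_{j,S}=0$ if $j\notin S$.
  Hence these relations hold if and only if
  \[ \ell_i=u_i+\sum_{S\ni i}x_S\beta_S \]
  for some $u_i,x_S\in\cO$, which are then unique.

  Finally, for such $\ell_i$ we have
  \[
    z_i^2+z_i=\theta_i(\ell_i)+\ell_i+\ell_i^2=u_i+u_i^2+\sum_{S\ni i}x_S^2b_S.
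  \]
  So the third relations are the equations \eqref{eq:split}.
\end{proof}

\begin{cor}\label{cor:criterion}
  Let $\cO=F$ be a field, and suppose that $b_1,\dots,b_s$ are $2$-independent.
  Then $A$ is split if and only if \eqref{eq:split} has a solution in $F$.
\end{cor}
\begin{proof}
  The square of a nonzero element $\sum c_S\beta_S$ of $L$ is $\sum c_S^2b_S$, which is a nonzero element of $F$.
  So $L$ is a field, of degree $2^s$ over $F$.
  The central simple algebra $A$ has degree $2^s$, so it is split if and only if it has a module of dimension $2^s$.
  Such a module is isomorphic to $L$ as an $L$-module, and Lemma~\ref{lem:modules} applies.
\end{proof}

\subsection{Fields of definition}

\begin{notat}\label{notat:generic}
  Let $k$ be a field and $m\ge1$.
  Let $k_0=k(b_1,\dots,b_m)$ be a rational function field.
  Let $F$ be the rational function field over $k_0$ in $2^m-1$ further variables $x_S$, indexed by the nonempty subsets $S\sub\{1,\dots,m\}$.
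  Put
  \[ a_i=\sum_{S\ni i}x_S^2b_S\qquad(1\le i\le m). \]
  The $b_i$ are $2$-independent in $F$, because $\partial/\partial b_i$ kills $F^2(b_1,\dots,b_{i-1})$ and does not kill $b_i$.
\end{notat}

\begin{prop}\label{prop:trdeg}
  In Notation~\ref{notat:generic}, let $K\sub F$ be a subfield containing $k_0(a_1,\dots,a_m)$ over which $\bigotimes_i[a_i,b_i)$ is split.
  Then $\trdeg(K/k_0)=2^m-1$.
\end{prop}
\begin{proof}
  By Corollary~\ref{cor:criterion} there are $u_i,x'_S\in K$ with $a_i=u_i^2+u_i+\sum_{S\ni i}(x'_S)^2b_S$.
  Putting $y_S=x_S+x'_S\in F$, we get
  \begin{equation}\label{eq:difference}
    u_i^2+\sum_{S\ni i}y_S^2b_S=u_i\qquad(1\le i\le m).
  \end{equation}

  For nonzero polynomials $f,g$ in the $x_S$ with coefficients in $k_0$, put $\deg(f/g)=\deg f-\deg g$, using the total degree.
  The \emph{leading part} of $f/g$ is the quotient of the top homogeneous components of $f$ and $g$.
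  We put $\deg 0=-\infty$.

  Fix $i$, and suppose that $u_i$ and the $y_S$ with $i\in S$ are not all zero.
  Let $d$ be the largest of their degrees.
  On the left of \eqref{eq:difference}, the leading parts of the terms of degree $2d$ cannot cancel, since the $b_S$, including $b_\varnothing=1$, are linearly independent over $F^2$.
  Thus $2d=\deg u_i\le d$, and so $d\le0$.

  It follows that $\deg y_S\le 0$ for every nonempty $S$, so that $x'_S$ has leading part $x_S$.
  Let $G$ be a nonzero polynomial over $k_0$ with top homogeneous component $G_e$.
  Then $G(x')$ is the sum of $G_e(x)$ and an element of degree less than $e$, so it is nonzero.
  Hence the $2^m-1$ elements $x'_S\in K$ are algebraically independent over $k_0$.
\end{proof}

\section{Pfister numbers}
\label{sec:pfister}

\subsection{The statements}

Theorem~\ref{thm:intro/growth} is the combination of the following two results.

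\begin{thm}\label{thm:upper}
  Let $q$ be a form of dimension $n>0$ over a field $F$, with trivial Arf and Clifford invariants.
  Then the class of $q$ lies in $I^3_q(F)$, and $\Pf(q)\le3\cdot2^{n/4}$.
\end{thm}

\begin{thm}\label{thm:lower}
  For every field $k$ and every even $n>0$, there are an extension $F/k$ and an $n$-dimensional form $q$ with class in $I^3_q(F)$ such that
  \[ \Pf(q)>\frac13\Bigl(2^{n/4}-\frac n2-1\Bigr). \]
\end{thm}

\subsection{Proof of Theorem~\ref{thm:upper}}
\label{ssec:upper}

Put $n=2m$, and write $q$ as the orthogonal sum of forms $b_j[1,c_j]$ for $1\le j\le m$.
Since the Arf invariant is trivial, Lemma~\ref{lem:relations} gives $\sum_j[1,c_j]=[1,\sum_jc_j]=0$.
With $w_j=c_j/b_j$ we therefore have
\[ q=\sum_{j=1}^m\pf{b_j,c_j}=\sum_{j=1}^mD(w_j,b_j) \]
in $W_q(F)$.

After reordering, we may assume that $b_1,\dots,b_s$ is a maximal $2$-independent subfamily of $b_1,\dots,b_m$, where $0\le s\le m$.
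All the $b_j$ then lie in $E=F^2(b_1,\dots,b_s)$, and we use the notation of Sect.~\ref{sec:chain}.
For $j>s$ we have
\[ D(w_j,b_j)=R(w_j,b_j)+\sum_{i\le s}D(w_j\,\partial_ib_j,b_i). \]
Collecting terms by the additivity of $D$, we find $a_1,\dots,a_s\in F$ such that
\begin{equation}\label{eq:reduced}
  q=\sum_{j>s}R(w_j,b_j)+\sum_{i\le s}\pf{b_i,a_i}.
\end{equation}

The first sum lies in $I^3_q(F)$ by Proposition~\ref{prop:estimate}.
Taking Clifford invariants in \eqref{eq:reduced}, we see that $\bigotimes_{i\le s}[a_i,b_i)$ is split.
By Corollary~\ref{cor:criterion} and \eqref{eq:partial}, there are $u_i\in F$ and $x\in E$ such that
\[ a_i=u_i^2+u_i+b_i\,\partial_ix\qquad(1\le i\le s). \]
(If $s=0$, take $x=0$.)
By Lemma~\ref{lem:relations}, we have $[1,a_i]=[1,b_i\,\partial_ix]$.
Hence $\pf{b_i,a_i}=D(\partial_ix,b_i)$ by Lemma~\ref{lem:symbol}(3).
Since $D(1,x)=0$, the second sum in \eqref{eq:reduced} is $R(1,x)$.
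Thus
\begin{equation}\label{eq:sum of R}
  q=R(1,x)+\sum_{j>s}R(w_j,b_j)
\end{equation}
is a sum of $t=m-s+1$ remainders.

We now apply Proposition~\ref{prop:estimate}.
If $s<\lceil m/2\rceil$, take $J=\varnothing$.
The length of $q$ is then at most $2^s+1\le3\cdot2^{m/2}$.

Otherwise, take $|I|=\lceil m/2\rceil$.
Since $t+1\le2^t$ and $t+|J|=m+1-|I|$, the length of $q$ is at most
\[
  2^{|I|}+2^{t+|J|}=2^{\lceil m/2\rceil}+2^{\lfloor m/2\rfloor+1}.
\]
This equals $3\cdot2^{m/2}$ if $m$ is even, and $2\sqrt2\cdot2^{m/2}$ if $m$ is odd.
In both cases it is at most $3\cdot2^{n/4}$.
\qed

\subsection{Proof of Theorem~\ref{thm:lower}}

For $n=2$ the right-hand side is negative, and we take the hyperbolic plane.
Otherwise put $n=2m+2$, with $m\ge1$, and adopt Notation~\ref{notat:generic}.
Consider the $n$-dimensional form
\[
  q=[1,a_1+\dots+a_m]\perp b_1[1,a_1]\perp\dots\perp b_m[1,a_m]
\]
over $F$.
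Its Arf invariant is trivial, and so is its Clifford invariant by Corollary~\ref{cor:criterion}.
By Theorem~\ref{thm:upper}, its class lies in $I^3_q(F)$.

Suppose that $q=\sum_{j=1}^r\pf{v_j,v'_j,c_j}$ in $W_q(F)$.
Let $K_1\sub F$ be the field generated over $k_0$ by all the $a_i$, $v_j$, $v'_j$ and $c_j$.
With $N=m+3r+1$, we have
\[ \trdeg(K_1/k_0)\le N-1. \]
Let $\varphi$ be the form over $K_1$ which is the orthogonal sum of the following $N$ binary forms:
\begin{gather*}
  \Bigl[1,\ \sum_ia_i+\sum_jc_j\Bigr];
  \qquad b_i[1,a_i]\quad(1\le i\le m);\\
  v_j[1,c_j],\quad v'_j[1,c_j],\quad v_jv'_j[1,c_j]\quad(1\le j\le r).
\end{gather*}
By Lemma~\ref{lem:relations}, its class in $W_q(K_1)$ is
\[ \sum_i\pf{b_i,a_i}+\sum_j\pf{v_j,v'_j,c_j}. \]
So $\varphi$ becomes hyperbolic over $F$, and its Clifford invariant over $K_1$ is the class of $\bigotimes_i[a_i,b_i)$.

Let $Z$ be the $K_1$-scheme of $N$-dimensional subspaces on which $\varphi$ vanishes.
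It has dimension $N(N-1)/2$ (see \cite[Ch.~XVI]{EKM}), and it has an $F$-point.
The residue field of the image of this point is an intermediate field $K_1\sub K\sub F$, with
\[ \trdeg(K/K_1)\le N(N-1)/2. \]
The form $\varphi$ is hyperbolic over $K$, so $\bigotimes_i[a_i,b_i)$ is split over $K$.
Proposition~\ref{prop:trdeg} gives
\[ 2^m-1\le N-1+N(N-1)/2. \]
Hence $2^{n/2}=2^{m+1}\le N(N+1)<(N+1)^2$.
Since $N+1=3r+n/2+1$, the claim follows.
\qed

\subsection{Example: henselian rings}

Over a local ring $\cO$, a $3$-fold Pfister form is a form $\langle1,-u\rangle\otimes\langle1,-v\rangle\otimes[1,a]$ such that $u$, $v$ and $1-4a$ are units.

\begin{cor}\label{cor:hensel}
  Let $\cO$ be a henselian local ring, of any characteristic, whose residue field $F$ has characteristic two.
  Let $q$ be a nonsingular form of rank $n$ over $\cO$ whose reduction has trivial Arf and Clifford invariants.
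  Then $q$ is Witt equivalent to a sum of at most $3\cdot2^{n/4}$ $3$-fold Pfister forms over $\cO$.
\end{cor}
\begin{proof}
  Decompose the reduction of $q$ by Theorem~\ref{thm:upper}.
  Lifting the entries of the summands gives Pfister forms $\rho_1,\dots,\rho_r$ over $\cO$.
  The form $\psi=-q\perp\rho_1\perp\dots\perp\rho_r$ has hyperbolic reduction.
  The scheme of isometries from $\psi$ to the hyperbolic form is smooth over $\cO$, being a torsor under the orthogonal group of a nonsingular form of even rank.
  As $\cO$ is henselian, $\psi$ is hyperbolic.
\end{proof}

\subsection{Example: symbol length}

\begin{cor}\label{cor:symbol}
  Let $q$ be as in Theorem~\ref{thm:upper}.
  Then $q$ is congruent modulo $I^4_q(F)$ to a sum of at most $n(n-2)/8$ $3$-fold Pfister forms.
\end{cor}
\begin{proof}
  We keep the notation of Subsect.~\ref{ssec:upper}.
  By \eqref{eq:sum of R} and Proposition~\ref{prop:estimate}, $q$ is a sum of elements $P(w;x,y)$ with $x,y\in E$.

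  By Lemma~\ref{lem:symbol}, $P$ is additive in each variable and symmetric in the last two, and a factor $c^2$ may be moved from any variable to any other.
  For nonzero $x,x',y$ we also have
  \[
    P(w;xx',y)+P(wx;x',y)+P(wx';x,y)=\pf{x,x',y,wxx'y}\in I^4_q(F).
  \]
  Expanding $x$ and $y$ into monomials, we deduce that
  \[
    P(w;x,y)\equiv\sum_{i,j}P(w\,\partial_ix\,\partial_jy;\,b_i,b_j)\pmod{I^4_q(F)}.
  \]
  Moreover, $P(w;b_i,b_i)=D(w,b_i^2)=0$.
  Hence $q\equiv\sum_{i<j\le s}P(w_{ij};b_i,b_j)$ for some $w_{ij}\in F$.
  Since $s\le n/2$, this sum has at most $n(n-2)/8$ terms.
\end{proof}

\section{Spin groups}
\label{sec:spin}

\subsection{The statement}

Let $\mathcal X$ be a smooth connected stack over a field $k$, which is the quotient of a scheme of finite type by a linear algebraic group.
Some vector bundle over $\mathcal X$ has a dense open substack which is a variety.
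By the no-name lemma (see \cite{CTS}), the stable birational type of this variety depends only on $\mathcal X$.
We call it the stable birational type of $\mathcal X$.

This type does not change on passing to a nonempty open substack, or to a vector bundle.
Nor does it change on passing to a torsor under $\Gm$ or $\Sp_n$, because these groups are rational and their torsors over fields are trivial.

\begin{thm}\label{thm:spin}
  Let $n=2m\ge4$, and let $\Spin_n$ be the split spin group over $k$.
  Then $B\Spin_n$ is stably rational.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:spin}}

Let $\Gamma$ be the even Clifford group of the hyperbolic form of dimension $n$, and let $\SO_n$ be the kernel of the Dickson invariant.
There are exact sequences (see \cite[\S 23]{KMRT})
\[
  1\to\Spin_n\to\Gamma\to\Gm\to1,
  \qquad
  1\to\Gm\to\Gamma\to\SO_n\to1.
\]
By the first, $B\Spin_n\to B\Gamma$ is a $\Gm$-torsor.
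It is therefore enough to treat $B\Gamma$.

The Clifford algebra of the hyperbolic form is a matrix algebra of degree $2^m$.
The second sequence thus identifies $\Gamma$ with $\SO_n\times_{\PGL_{2^m}}\GL_{2^m}$.
So an object of $B\Gamma$ over a $k$-algebra $\cO$ consists of:
\begin{itemize}
  \item a nonsingular form $q$ of rank $n$;
  \item an orientation, that is, an $\cO$-algebra homomorphism from the centre of the even Clifford algebra $C_0(q)$ to $\cO$;
  \item a locally free module $M$ of rank $2^m$, with an isomorphism of algebras $C(q)\simeq\End(M)$.
\end{itemize}

Add to these data a symplectic basis $e_1,f_1,\dots,e_m,f_m$ for the polar form of $q$, and a vector $\mu\in M$.
This amounts to passing to an $\Sp_n$-torsor and then to a vector bundle.
Let $Y$ be the open substack on which the $b_i=q(e_i)$ are units and the vectors $(\prod_{i\in S}e_i)\mu$ form a basis of $M$.
It suffices to show that $Y$ is a nonempty rational variety.

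On $Y$, put $a_i=q(e_i)q(f_i)$, $\beta_i=e_i$ and $z_i=e_if_i$.
The form $q$ is determined by the $a_i$ and $b_i$, and the elements $z_i,\beta_i$ identify $C(q)$ with $\bigotimes_i[a_i,b_i)$.
The centre of $C_0(q)$ has basis $1$ and $\sum_iz_i$.
An orientation is therefore an element $\tau\in\cO$ with $\tau^2+\tau=\sum_ia_i$.

The vector $\mu$ identifies $M$ with the subalgebra $L$ generated by the $\beta_i$.
By Lemma~\ref{lem:modules}, the action of $C(q)$ on $M$ is then given by a solution $(u_i,x_S)$ of \eqref{eq:split}.
Conversely, every solution gives a homomorphism $C(q)\to\End(L)$.
It is an isomorphism, because both sides are Azumaya algebras of the same degree.

We use \eqref{eq:split} to eliminate the $a_i$, and put $\sigma=\tau+\sum_iu_i$.
This exhibits $Y$ as the scheme with coordinates $b_i^{\pm1}$, $u_i$, $x_S$ and $\sigma$, subject to the single equation
\[
  \sigma^2+\sigma=\sum_{|S|\text{ odd}}x_S^2b_S.
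\]
In particular, $Y$ is nonempty.
It is irreducible, being open in a smooth connected stack.
The equation has degree one in $b_1$, and the coefficient of $b_1$ does not vanish identically on $Y$.
Solving for $b_1$ shows that $Y$ is rational.
\qed

\end{document}
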